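\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\ep{\varepsilon}
\def\bbZ{\mathbb{Z}}
\def\bbR{\mathbb{R}}
\def\cT{\mathcal{T}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cS{\mathcal{S}}
\def\sD{\mathscr{D}}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[Muckenhoupt's $C_p$ Conjecture]{Sharp Weighted Control of Multilinear Fractional and Singular Integrals: A Proof of Muckenhoupt's $C_p$ Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the weights $w$ for which $m$-linear fractional integrals and Calder\'on--Zygmund operators are controlled in $L^q(w)$, $q>1/m$, by the corresponding maximal operators. For linear singular integrals this proves Muckenhoupt's conjecture of 1981 that the $C_p$ condition is necessary and sufficient. We also determine the size of the best constant for every weight. For fractional integrals the answer is a $C_p$ condition in which Hausdorff content replaces Lebesgue measure.
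\end{abstract}
\maketitle

\section{Introduction and Main Results}

Weighted estimates for an integral operator are often obtained by comparing it with a maximal operator. For $\vec f=(f_1,\dots,f_m)$, the multilinear fractional maximal function and fractional integral are
\[
\mathcal M_\alpha(\vec f)(x)=\sup_{Q\ni x}|Q|^{\frac\alpha n-m}\prod_{i=1}^m\int_Q|f_i|,\qquad 0\le\alpha<mn,
\]
and
\[
\mathcal I_\alpha(\vec f)(x)=\int_{\bbR^{mn}}\frac{f_1(y_1)\cdots f_m(y_m)}{(|x-y_1|+\dots+|x-y_m|)^{mn-\alpha}}\,d\vec y,\qquad 0<\alpha<mn.
\]
Here $Q$ is a half-open cube with sides parallel to the axes. We write $\ell(Q)$ for its sidelength, $\mathcal M$ for $\mathcal M_0$, and $M$ for the Hardy--Littlewood maximal operator. The comparison in question is
\begin{equation}\label{eq:MW}
\|\mathcal I_\alpha(\vec f)\|_{L^q(w)}\le N\|\mathcal M_\alpha(\vec f)\|_{L^q(w)}.
\end{equation}
It was proved for $w\in A_\infty$ by Muckenhoupt and Wheeden \cite{MW} when $m=1$, and by Moen \cite{Mo} in general. Li, Moen and Sun \cite{LMS} found sharp one weight bounds for both operators in certain ranges of exponents, and a two weight bound for $\mathcal M_\alpha$. Since \eqref{eq:MW} turns every bound for $\mathcal M_\alpha$ into a bound for $\mathcal I_\alpha$, one wants to know exactly when it holds. For $m=1$, P\'erez and Wheeden \cite{PW} weakened $A_\infty$ to conditions involving Hausdorff content. We know of no earlier necessary and sufficient condition.

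For $\alpha=0$ the question is classical. The inequality becomes
\begin{equation}\label{eq:CF}
\|T(\vec f)\|_{L^q(w)}\le N\|\mathcal M(\vec f)\|_{L^q(w)},
\end{equation}
where $T$ is an $m$-linear Calder\'on--Zygmund operator \cite{GT} and the $f_i$ are bounded with compact support. For $w\in A_\infty$ it is due to Coifman and Fefferman \cite{CF} when $m=1$; see \cite{LOPTT} for $m\ge2$. Put
\[
\cT_p(Q)=\int_{\bbR^n}(M\chi_Q)^p\,dw.
\]
A weight belongs to $C_p$ if there are $K\ge1$ and $0<\delta\le1$ such that
\begin{equation}\label{eq:Cp}
w(E)\le K\Big(\frac{|E|}{|Q|}\Big)^{\delta}\cT_p(Q)
\end{equation}
for all cubes $Q$ and measurable $E\subset Q$.

In \cite{Mu}, Muckenhoupt showed that $C_p$ is necessary for \eqref{eq:CF} when $T$ is the Hilbert transform and $q=p\in(1,\infty)$. He conjectured that it is sufficient. Sawyer \cite{Sa} extended the necessity to the Riesz transforms and proved that $C_{p+\ep}$ is sufficient for every $\ep>0$. This left the conjecture open, because there are $C_p$ weights that lie in no $C_{p+\ep}$ \cite{KM}. Cejas, Li, P\'erez and Rivera-R\'ios \cite{CLPR} gave a multilinear version of Sawyer's theorem. Weaker sufficient conditions appear in \cite{CLRT,Le}, and Lerner \cite{Le} characterized weak type versions of the inequality by a formally stronger condition $SC_p$. Canto \cite{Ca} introduced the constant
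\[
[w]_{C_p}=\sup_Q\frac1{\cT_p(Q)}\int_QM(w\chi_Q)
\]
and bounded $N$ in Sawyer's theorem by a multiple of $(1+[w]_{C_{p+\ep}})\log(e+[w]_{C_{p+\ep}})$.

In this paper, we prove the conjecture and characterize both \eqref{eq:MW} and \eqref{eq:CF}. The relevant tail is $\cT_{q(m-\alpha/n)}$. If it is infinite for one cube, then it is infinite for all cubes. The inequalities are then trivial, since their right sides are infinite unless some $f_i$ vanishes. \emph{So we always assume that $w\neq0$ and that the tails appearing in a statement are finite.}

Let $N_T(w)$ be the best constant in \eqref{eq:CF}. For $1\le j\le n$, the $m$-linear Riesz transforms are
\[
\mathcal R_j(\vec f)(x)=\mathrm{p.v.}\int_{\bbR^{mn}}\frac{(x-y_1)_j\,f_1(y_1)\cdots f_m(y_m)}{(|x-y_1|^2+\dots+|x-y_m|^2)^{(mn+1)/2}}\,d\vec y.
\]

\begin{Theorem}\label{thm:m1}
Suppose that $m\ge1$, $1/m<q<\infty$ and $p=mq$. If $w\in C_p$, then for every $m$-linear Calder\'on--Zygmund operator $T$,
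\[
\|T(\vec f)\|_{L^q(w)}\le C_{T,m,n,q}\,(1+[w]_{C_p})\,\|\mathcal M(\vec f)\|_{L^q(w)}.
\]
Conversely, if $w$ is a weight for which \eqref{eq:CF} holds with $T=\mathcal R_1,\dots,\mathcal R_n$, then $w\in C_p$ and
\[
1+\max_jN_{\mathcal R_j}(w)\simeq1+[w]_{C_p},
\]
with constants depending only on $m$, $n$ and $q$.
\end{Theorem}

The case $m=1$ is Muckenhoupt's conjecture. Both the $\ep$ and the logarithm are removed, and the resulting bound is sharp for each individual weight.

The same gap between $C_p$ and $C_{p+\ep}$ occurs in Yabuta's work \cite{Ya} on the Fefferman--Stein inequality. Let $M^\#f(x)=\sup_{Q\ni x}\inf_c|Q|^{-1}\int_Q|f-c|$.

\begin{Theorem}\label{thm:m2}
Suppose that $1<p<\infty$ and $w$ is a weight. The inequality
\begin{equation}\label{eq:FS}
\|f\|_{L^p(w)}\le N\|M^\#f\|_{L^p(w)}
\end{equation}
holds for all locally integrable $f$ with $|\{|f|>\lambda\}|<\infty$ for every $\lambda>0$ if and only if $w\in C_p$. The best constant satisfies $1+N\simeq1+[w]_{C_p}$.
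\end{Theorem}

Since $SC_p\subset C_p$ and the weak type version of \eqref{eq:FS} implies $SC_p$ \cite{Le}, it follows that $SC_p=C_p$.

For fractional integrals we allow singular measures. Recall the Hausdorff content $\mathcal H^\beta(E)=\inf\{\sum_j\ell(Q_j)^\beta:E\subset\bigcup_jQ_j\}$.

\begin{Theorem}\label{thm:m3}
Suppose that $0<\alpha<mn$, $1/m<q<\infty$ and $w$ is a locally finite Borel measure. Put $d=n-\alpha/m$ and $p=mq$. Then \eqref{eq:MW} holds for all $f_i\ge0$ if and only if there are $\beta\in(d,n]$, $K\ge1$ and $0<\delta\le1$ such that
\begin{equation}\label{eq:C}
w(E)\le K\Big(\frac{\mathcal H^\beta(E)}{\ell(Q)^\beta}\Big)^{\delta}\cT_{dp/n}(Q)
\end{equation}
for all cubes $Q$ and Borel sets $E\subset Q$.
\end{Theorem}

When $\beta=d=n$, condition \eqref{eq:C} is \eqref{eq:Cp}. The three upper bounds come from a single estimate. Call a function $\mu$ from cubes to $[0,\infty)$ \emph{superadditive} if $\sum_j\mu(Q_j)\le\mu(Q)$ for disjoint cubes $Q_j\subset Q$. Set
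\[
\theta(Q)=\frac{\mu(Q)}{\ell(Q)^d},\qquad \theta^*(x)=\sup\{\theta(Q):x\in\operatorname{int}Q\}.
\]
Dyadic grids and sparse families are recalled in Section 2.

\begin{Theorem}\label{thm:m4}
Suppose that $1<p<\infty$, $r>0$, $\mu$ is superadditive, $\cS$ is a subfamily of a dyadic grid, and $w$ satisfies \eqref{eq:C}. Assume that either $0<d<\beta\le n$, or $d=\beta=n$ and $\cS$ is sparse. Then
\[
\Big\|\sum_{Q\in\cS}\theta(3Q)^r\chi_Q\Big\|_{L^{p/r}(w)}\le C\,\|(\theta^*)^r\|_{L^{p/r}(w)},
\]
where $C$ depends only on $n,d,p,r,\beta,K,\delta$. If $d=n$, then $C\le C_{n,p,r,K}\,\delta^{-1}$.
\end{Theorem}

Here is the idea. The $C_p$ condition charges a tail to each cube on which it is used. If $f$ is concentrated near a point and the condition is used on every level set, then the same tail is charged once per level, and a logarithm is lost. We use the condition only on cubes whose density is, up to a fixed factor, at most that of some ancestor. The mass decays geometrically along nested sequences of the cubes we select. Their tails then add up to an expression of the same kind as the one being estimated, and can be absorbed. Absorbing sums of tails is an idea of Sawyer \cite{Sa}; the selection of the cubes is what makes it work at the exponent $p$.

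\section{Proof of Theorem~\ref{thm:m4}}

A dyadic grid is a family $\sD=\bigcup_{k\in\bbZ}\sD_k$ such that, for some $a>0$, each $\sD_k$ is a translate of $\{a2^{-k}([0,1)^n+j):j\in\bbZ^n\}$ and refines $\sD_{k-1}$. The parent of $Q\in\sD$ is denoted by $\widehat Q$. We call $\cS\subset\sD$ sparse if $\sum_{Q\in\cS,\,Q\subset R}|Q|\le C_n|R|$ for all $R\in\sD$, with a fixed dimensional constant $C_n$. We need the three lattice theorem.

\begin{Proposition}[see \cite{LN}]\label{prop:three}
A dyadic grid splits into $3^n$ classes such that, for each class, the triples $3Q$ of its cubes form a dyadic grid.
\end{Proposition}

Indeed, when $n=1$ the triples of one generation form three partitions of $\bbR$, and bisection maps these onto the three partitions of the next generation. For $n>1$ one takes products.

From now on $\cT=\cT_{dp/n}$. In this section, constants may depend on $n,d,p,r,\beta,K$, but not on $\delta$. If $x_Q$ is the center of $Q$, then $M\chi_Q(x)\simeq(1+|x-x_Q|/\ell(Q))^{-n}$. Hence $\cT(15Q)\simeq\cT(3Q)\simeq\cT(Q)$, and in any dyadic grid
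\begin{equation}\label{eq:tail}
\cT(Q)\simeq\sum_{P\in\sD,\,P\supset Q}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{dp}w(3P),\qquad Q\in\sD.
\end{equation}

Let $\sD$ be the grid containing $\cS$. By monotone convergence we may assume that $\cS$ is finite. Replace $\mu(Q)$ by the maximum of $\sum_j\mu(3Q_j)$ over families of disjoint triples $3Q_j\subset Q$ with $Q_j\in\cS$. The new function is superadditive, is no larger than the old one, and has the same values on the triples of $\cS$. It is bounded, and it vanishes on cubes that contain none of these triples.

For $Q\in\sD$ write $\mu_Q=\mu(3Q)$ and $\theta_Q=\theta(3Q)$. Cubes with $\mu_Q=0$ are omitted from all sums. Since the tails are finite,
\begin{equation}\label{eq:finite}
\sum_{Q\in\sD}\theta_Q^p\,w(3Q)<\infty.
\end{equation}
Put $\rho=2^{d/2}$, and define the level of $Q$ by
\[
\lev(Q)=i\quad\text{if}\quad\rho^i\le\theta_Q<\rho^{i+1}.
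\]
For each $i$, only finitely many cubes have level at least $i$. Note also that $\theta^*\gtrsim\theta_Q$ on $9Q$.

We say that a sequence $c=\{c_Q\}_{Q\in\sD}$ is \emph{admissible} if $0\le c_Q\le1$ and, in the case $d=n$, also
\begin{equation}\label{eq:adm}
\sum_{Q\subset R,\ \lev(Q)=i}c_Q|Q|\le|R|\qquad(R\in\sD,\ i\in\bbZ).
\end{equation}
The indicator of $\cS$ is a bounded multiple of an admissible sequence. The quantity to be absorbed is
\[
X=\sup_{c\text{ admissible}}\ \sum_{Q\in\sD}c_Q\theta_Q^p\,w(3Q),
\]
which is finite by \eqref{eq:finite}.

Fix one class $\mathscr C$ from Proposition~\ref{prop:three}. For $Q\in\mathscr C$ let
\[
\lev^*(Q)=\max\{\lev(R):R\in\mathscr C,\ 3R\supsetneq3Q\}.
\]
Call $Q$ a \emph{record} if $\lev(Q)>\lev^*(Q)$. The other cubes of $\mathscr C$ are divided into the families
\[
\cF_{k,i}=\{Q\in\mathscr C:\lev(Q)=i,\ \lev^*(Q)=i+k\},\qquad k\ge0,\ i\in\bbZ.
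\]
Let $\cG_{k,i}$ consist of the cubes of $\cF_{k,i}$ whose triples are maximal, and let $\cG_k=\bigcup_i\cG_{k,i}$. The next lemma is the key point.

\begin{Lemma}\label{lm:pack}
For every $k\ge0$ and $P\in\sD$,
\[
\sum_{G\in\cG_k,\ G\subset P}\mu_G^p\lesssim\mu_P^p.
\]
\end{Lemma}
\begin{proof}
Let $G,G'\in\cG_k$ with $3G'\subsetneq3G$. Then $\lev^*(G')\ge\lev^*(G)$. Equality would put both cubes in the same $\cF_{k,i}$, contradicting the maximality of $3G'$. Thus
\[
\lev^*(G')>\lev^*(G)\ge\lev(G).
\]
So the maximum defining $\lev^*(G')$ is attained at a cube $R$ with $3G'\subsetneq3R\subsetneq3G$. Since $G'$ is not a record, $\lev(R)\ge\lev(G')$, and hence $\theta_{G'}\le\rho\theta_R$. As $\ell(R)\ge2\ell(G')$, we get
\[
\mu_{G'}\le\rho2^{-d}\mu_R\le\rho^{-1}\mu_G.
\]
Now consider the triples $3G\subset3P$ of the cubes in the sum. Those that are strictly contained in exactly $j$ others are disjoint and satisfy $\mu_G\le\rho^{-j}\mu_P$. By superadditivity they contribute at most $\rho^{-j(p-1)}\mu_P^p$. Since $p>1$, we can sum over $j\ge0$.
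\end{proof}

\begin{Lemma}\label{lm:close}
For every $k\ge0$,
\[
\sum_{G\in\cG_k}\theta_G^p\,\cT(G)\lesssim X.
\]
\end{Lemma}
\begin{proof}
By \eqref{eq:tail}, the left side is comparable to
\[
\sum_{P\in\sD}b_P\theta_P^p\,w(3P),\qquad\text{where}\quad b_P=\mu_P^{-p}\sum_{G\in\cG_k,\ G\subset P}\mu_G^p.
\]
It suffices to show that $b$ is a bounded multiple of an admissible sequence. Lemma~\ref{lm:pack} gives $b_P\lesssim1$, which settles the case $d<n$.

Let $d=n$ and fix $i$. Let $\Lambda$ be the least constant such that
\begin{equation}\label{eq:Lambda}
\sum_{P\subset R,\ \lev(P)=i}b_P|P|\le\Lambda|R|\qquad(R\in\sD).
\end{equation}
It is finite because there are finitely many cubes of level $i$. To estimate it we may assume that $\lev(R)=i$, by passing to the maximal cubes of that level in $R$.

Put $B=2\cdot9^n\rho$, and let $\mathcal V$ be the family of maximal dyadic $V\subset R$ with $\theta_V>B\rho^i$. Then $V\ne R$, so $\theta_V\le2^n\theta_{\widehat V}\le2^nB\rho^i$. In each class, the maximal triples $3V$ are disjoint subcubes of $3R$. Therefore
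\[
\sum_{V\in\mathcal V}|V|\le\Big|\bigcup_{V\in\mathcal V}3V\Big|\le3^n\frac{\mu_R}{B\rho^i}\le\frac12|R|.
\]
Thus the cubes $P$ contained in some $V$ contribute at most $\Lambda|R|/2$ to the left side of \eqref{eq:Lambda}.

Let $\mathcal A$ consist of $\mathcal V$ together with the cubes $G\in\cG_k$, $G\subset R$, that lie in no $V$. If $P\subset R$ has level $i$ and lies in no $V$, then it contains every $V$ that it meets. Applying Lemma~\ref{lm:pack} to these $V$, we get
\[
b_P|P|\lesssim\rho^{-ip}|P|^{1-p}\sum_{S\in\mathcal A,\ S\subset P}\mu_S^p.
\]
Since $\sum_{P\supset S}|P|^{1-p}\lesssim|S|^{1-p}$, all such $P$ together contribute at most
\[
C\sum_{S\in\mathcal A}(\rho^{-i}\theta_S)^p|S|\le C'|R|.
\]
In the last step we used that $\theta_S\lesssim\rho^i$ on $\mathcal A$, that the cubes of $\mathcal V$ are disjoint, and that the cubes of $\cG_k$ of any one level are disjoint. Hence $\Lambda\le\Lambda/2+C'$.
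\end{proof}

For an admissible sequence $c$, define
\[
h_{k,i}=\sum_{Q\in\cF_{k,i}}c_Q\chi_{3Q}.
\]
This function is supported on the disjoint cubes $3G$, $G\in\cG_{k,i}$.

\begin{Lemma}\label{lm:JN}
There is $\gamma>0$ such that for $G\in\cG_{k,i}$ and $t>0$,
\[
\mathcal H^\beta(\{x\in3G:h_{k,i}(x)>t\})\lesssim e^{-\gamma t}\ell(3G)^\beta.
\]
\end{Lemma}
\begin{proof}
Let $d=n$ and $R\in\mathscr C$. Applying \eqref{eq:adm} to the $3^n$ dyadic cubes that make up $3R$, we get
\[
\sum_{Q\in\cF_{k,i},\ 3Q\subset3R}c_Q|3Q|\le3^n|3R|.
\]
The claim is now the John--Nirenberg inequality for Carleson sequences in the grid of triples.

Let $d<n$. Since $c_Q\le1$, the set is covered by those triples $3Q\subset3G$, $Q\in\cF_{k,i}$, that are strictly contained in exactly $\lfloor t\rfloor$ others. They are disjoint and have $\ell(Q)\le2^{-\lfloor t\rfloor}\ell(G)$. Moreover, $\sum\ell(3Q)^d\le\rho^{-i}\mu_G\le\rho\,\ell(3G)^d$. Therefore $\sum\ell(3Q)^\beta\le\rho\,2^{-(\beta-d)\lfloor t\rfloor}\ell(3G)^\beta$.
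\end{proof}

The last lemma is needed only for the sharp dependence on $\delta$. It shows that the tails enter with a fixed power of the density.

\begin{Lemma}\label{lm:local}
Let $d=n$ and $0<\eta\le1$. Let $\mathcal Q$ be a finite disjoint family in a dyadic grid, and suppose that $E\subset\bigcup\mathcal Q$ satisfies $|E\cap Q|\le\eta^2|Q|$ for $Q\in\mathcal Q$. Then
\[
w(E)\lesssim\eta\sum_{Q\in\mathcal Q}\cT(Q)+\eta^\delta\,w\Big(\bigcup_{Q\in\mathcal Q}3Q\Big).
\]
\end{Lemma}
\begin{proof}
By \eqref{eq:Cp}, $w$ is absolutely continuous. Let $|Q|\tau(Q)$ denote the right side of \eqref{eq:tail} in the given grid. Then
\[
\tau(P)=\frac{w(3P)}{|P|}+2^{-n(p-1)}\tau(\widehat P).
\]
For each $Q\in\mathcal Q$ take the maximal dyadic $P\subset Q$ with $\tau(P)>\tau(Q)$, and let $\mathcal P$ be the family of all these cubes. Since $\tau(\widehat P)\le\tau(Q)<\tau(P)$, we have
\[
\cT(P)\lesssim w(3P)\qquad\text{and}\qquad w(P)\le2^n\tau(Q)|P|.
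\]
By the Lebesgue differentiation theorem, $w\le\tau(Q)$ a.e.\ on $Q\setminus\bigcup\mathcal P$.

Put $F=\bigcup_{Q\in\mathcal Q}\{x\in Q:w(x)>\tau(Q)/\eta\}$. Then $w(E\setminus F)\le\eta\sum_Q|Q|\tau(Q)$, which gives the first term. The set $F$ is covered by $\mathcal P$ up to a null set, and $|F\cap P|\le2^n\eta|P|$ for $P\in\mathcal P$. By Vitali's lemma there are $P_j\in\mathcal P$ with disjoint triples such that each $P\in\mathcal P$ lies in some $15P_j$. Let $F_j$ be the union of the sets $F\cap P$ with $P\subset15P_j$. Then $|F_j|\le2^n\eta|15P_j|$, so \eqref{eq:Cp} gives
\[
w(F)\le\sum_jw(F_j)\lesssim\eta^\delta\sum_j\cT(P_j)\lesssim\eta^\delta\sum_jw(3P_j)\le\eta^\delta\,w\Big(\bigcup_{Q\in\mathcal Q}3Q\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:m4}]
Let $c$ be admissible and $A\ge1$. Define
\[
g_{k,j}=\sup_i\rho^i\chi_{\{h_{k,i}>jA\}},\qquad k,j\ge0.
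\]
We claim that for every $s>0$,
\begin{equation}\label{eq:point}
\sum_{Q\in\mathscr C}c_Q\theta_Q^s\chi_{3Q}\le C_sA\Big((\theta^*)^s+\sum_{j\ge1}\sum_{k=0}^{j-1}g_{k,j}^s\Big).
\end{equation}
The records whose triples contain a given point have distinct levels, so they contribute at most $C_s(\theta^*)^s$. Since $h_{k,i}\le A\sum_{j\ge0}\chi_{\{h_{k,i}>jA\}}$, the other cubes contribute at most $C_sA\sum_{k,j\ge0}g_{k,j}^s$. On the set $\{h_{k,i}>0\}$ we have $\theta^*\gtrsim\rho^{i+k}$, and so $g_{k,j}\lesssim\rho^{-k}\theta^*$. Hence the terms with $j\le k$ add up to at most $C_sA(\theta^*)^s$. This proves \eqref{eq:point}.

By \eqref{eq:C}, Lemma~\ref{lm:JN} and Lemma~\ref{lm:close},
\begin{equation}\label{eq:g}
\begin{split}
\int g_{k,j}^p\,dw&\le\sum_i\rho^{ip}\,w(\{h_{k,i}>jA\})\\
&\lesssim e^{-\gamma\delta jA}\sum_{G\in\cG_k}\theta_G^p\,\cT(G)\lesssim e^{-\gamma\delta jA}X.
\end{split}
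\end{equation}
Integrate \eqref{eq:point} with $s=p$, sum over the $3^n$ classes, and take the supremum over $c$. We get
\[
X\le CA\|\theta^*\|_{L^p(w)}^p+CA\Big(\sum_{j\ge1}je^{-\gamma\delta jA}\Big)X.
\]
If $A$ is a large multiple of $\delta^{-2}$, the coefficient of $X$ on the right is at most $1/2$. Since $X$ is finite,
\begin{equation}\label{eq:X}
X\lesssim\delta^{-2}\|\theta^*\|_{L^p(w)}^p.
\end{equation}

Now we use \eqref{eq:point} again, with $s=r$, $A=1/\delta$, and $c$ a multiple of the indicator of $\cS$. By \eqref{eq:g} and \eqref{eq:X},
\[
\int g_{k,j}^p\,dw\lesssim\delta^{-2}e^{-\gamma j}\|\theta^*\|_{L^p(w)}^p.
\]
The $\min\{1,p/r\}$-th power of the quasi-norm of $L^{p/r}(w)$ is subadditive, so we can sum the series in \eqref{eq:point}. This proves the inequality of the theorem.

Finally, let $d=n$. Apply Lemma~\ref{lm:local} to $\mathcal Q=\{3G:G\in\cG_{k,i}\}$ and $E=\{h_{k,i}>j/\delta\}$. By Lemma~\ref{lm:JN} we may take $\eta^2=\min\{1,Ce^{-\gamma j/\delta}\}$. Since $\theta^*\gtrsim\rho^i$ on each $9G$, Lemma~\ref{lm:close} and \eqref{eq:X} give, for $j\ge1$,
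\[
\int g_{k,j}^p\,dw\lesssim e^{-\gamma j/(2\delta)}X+e^{-\gamma j/2}\|\theta^*\|_{L^p(w)}^p\lesssim e^{-\gamma j/4}\|\theta^*\|_{L^p(w)}^p.
\]
This bound is independent of $\delta$. So the only dependence on $\delta$ is the factor $A=1/\delta$ in \eqref{eq:point}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:m1} and Theorem~\ref{thm:m2}}

First we prove a self-improvement lemma in the spirit of Gehring \cite{Ge}. We allow $0<d\le n$, since the lemma is also used for Theorem~\ref{thm:m3}. Let $\kappa=\infty$ if $d=n$, and $\kappa=m$ if $d<n$. The variables $t$ and $R$ range over integer powers of $2$. Define
\[
\cT(x,t)=\int\min\Big\{1,\frac t{|x-y|}\Big\}^{dp}dw(y),\qquad u(x,t)=t^{-d}\cT(x,t),
\]
and $U(x,R)=\|\{u(x,t)\}_{t\le R}\|_{\ell^\kappa}$. We have $\cT(x,t)\simeq\cT(Q)$ if $x\in Q$ and $t\simeq\ell(Q)$. There is $C_0\ge1$ such that
\begin{equation}\label{eq:harnack}
u(x,t)\le C_0u(y,t')\qquad\text{if }|x-y|\le3t\text{ and }t'\in\{t,2t\}.
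\end{equation}
Put $\sigma=d(p-1)/2$. Splitting the integral at $B(x,t)$ gives
\begin{equation}\label{eq:step}
u(x,t/2)\le2^{-2\sigma}u(x,t)+2^dt^{-d}w(B(x,t)).
\end{equation}
Call $B(x,t)$ \emph{heavy} if $u(x,t/2)>2^{-\sigma}u(x,t)$. By \eqref{eq:step}, a heavy ball satisfies $\cT(x,t)\lesssim w(B(x,t))$.

\begin{Lemma}\label{lm:self}
There is $\ep_0=\ep_0(n,d,p)>0$ with the following property. Suppose that for some $L\ge e$ and all $z$ and $R$,
\begin{equation}\label{eq:H}
w(\{y\in B(z,3R):U(y,R)>Lu(z,R)\})\le\ep_0\cT(z,R).
\end{equation}
Then \eqref{eq:C} holds with $K=K(n,d,p)$ and $\delta=1/(2\log L)$. Here $\beta=n$ if $d=n$, and $\beta$ is some number in $(d,n]$ if $d<n$.
\end{Lemma}
\begin{proof}
In this proof $C$, $C_1$ and $K_1$ depend only on $n,d,p$. Put $\delta_0=1/\log L$, and let $0<\eta\le1/C_0$ be a number to be chosen. If $d<n$, put
\[
A=(C_0L/\eta)^m,\qquad\beta=d+\min\{1/A,\ \sigma,\ n-d\}.
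\]
Let $v(x,t)=t^{-\beta}\cT(x,t)$. Fix $\lambda>0$ and a radius $t_0$, and define
\[
\Omega(R)=\{x:v(x,t)>\lambda\text{ for some }t\text{ with }t_0\le t\le R\}.
\]
We prove by induction on $R/t_0$ that for all $z$,
\begin{equation}\label{eq:ind}
w(\Omega(R)\cap B(z,2R))\le K_1\Big(\frac{v(z,R)}\lambda\Big)^{\delta_0}\cT(z,R).
\end{equation}
The set is empty if $R<t_0$. For the inductive step we dilate and multiply $w$ by a constant so that $R=1$ and $\cT(z,1)=1$. Since $w(B(z,3))\le C$ and $L^{\delta_0}=e$, inequality \eqref{eq:ind} holds for $\lambda\le2C_0^2L$ once $K_1$ is large. So let $\lambda>2C_0^2L$.

Given $x\in\Omega(1)\cap B(z,2)$, let $t'_x$ be the largest $t\le1$ such that
\[
\text{(i)}\ \ \|\{u(x,t')\}_{t\le t'\le1}\|_{\ell^\kappa}>C_0L\qquad\text{or}\qquad\text{(ii)}\ \ u(x,t)<\eta.
\]
If $d=n$, such a radius exists because $x\in\Omega(1)$. If $d<n$, at most $A$ consecutive radii starting from $1$ can fail both conditions, so it exists and $t_x'\ge2^{-A}$. By \eqref{eq:harnack}, in both cases $t_x'<1$ and
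\[
v(x,t)\le2u(x,t)\le2C_0^2L<\lambda\qquad(t_x'\le t\le1).
\]
If $B(x,t)$ is not heavy, then $v(x,t/2)\le v(x,t)$, because $\beta-d\le\sigma$. Since $x\in\Omega(1)$, there is therefore a largest $t_x\le t_x'$ for which $B(x,t_x)$ is heavy. Moreover, $x\in\Omega(t_x)$ and $v(x,t_x)\le v(x,t'_x)$. Thus $v(x,t_x)\le CL$ if (i) holds at $t_x'$, and $v(x,t_x)\le2\eta$ otherwise.

Selecting in order of decreasing radius, we obtain finitely many disjoint balls $B_j=B(x_j,t_{x_j})$ such that
\[
\Omega(1)\cap B(z,2)\subset\bigcup_j\big(\Omega(t_{x_j})\cap B(x_j,2t_{x_j})\big).
\]
All $B_j$ lie in $B(z,3)$. Those of type (i) lie in $\{U(\cdot,1)>L\}$ by \eqref{eq:harnack}, so their total measure is at most $\ep_0$. The inductive hypothesis and the heaviness of $B_j$ give
\begin{align*}
w(\Omega(1)\cap B(z,2))&\le CK_1\lambda^{-\delta_0}\sum_jv(x_j,t_{x_j})^{\delta_0}w(B_j)\\
&\le K_1\lambda^{-\delta_0}\,C_1(\ep_0+\eta^{\delta_0}).
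\end{align*}
Choose $\ep_0=1/(2C_1)$, and choose $\eta$ with $\eta^{\delta_0}\le1/(2C_1)$. This proves \eqref{eq:ind}. Letting $t_0\to0$, we may drop the lower bound on $t$ in the definition of $\Omega(R)$.

Now let $E\subset Q$ and $\mathcal H^\beta(E)\le\zeta\ell(Q)^\beta$ with $0<\zeta\le1$. Take $z\in Q$, a radius $R\simeq\ell(Q)$ larger than the diameter of $Q$, and $\lambda=\zeta^{-1/2}v(z,R)$. For $x\notin\Omega(R)$ we have $w(B(x,t))\le\lambda t^\beta$ for all $t\le R$. Hence
\[
w(E\setminus\Omega(R))\lesssim\lambda\mathcal H^\beta(E)\lesssim\zeta^{1/2}\cT(Q).
\]
By \eqref{eq:ind}, $w(E\cap\Omega(R))\lesssim\zeta^{\delta_0/2}\cT(Q)$. This proves \eqref{eq:C}.
\end{proof}

To verify \eqref{eq:H} we again normalize so that $R=1$ and $\cT(z,1)=1$. Let $\nu$ be the restriction of $w$ to $B(z,4)$, so that $\nu(\bbR^n)\lesssim1$. Iterating \eqref{eq:step} and using Young's inequality for sequences, we get
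\begin{equation}\label{eq:U}
U(y,1)\lesssim1+\|\{t^{-d}\nu(B(y,t))\}_{t\le1}\|_{\ell^\kappa},\qquad y\in B(z,3).
\end{equation}

For the rest of this section $d=n$. Closely related forms of the next lemma are in \cite{Mu,Sa,Ca}. We need arbitrary $s>0$ and the dependence on $a$.

\begin{Lemma}\label{lm:log}
Suppose that $s>0$, $a\ge1$, and the weight $w$ satisfies
\begin{equation}\label{eq:log}
w(E)\Big(\log\frac{|Q|}{|E|}\Big)^s\le a^s\cT(Q)\qquad(E\subset Q,\ |E|>0).
\end{equation}
Then \eqref{eq:Cp} holds with $K\simeq1$ and $\delta\simeq1/a$, and $[w]_{C_p}\lesssim a$. The constants depend only on $n,p,s$.
\end{Lemma}
\begin{proof}
By \eqref{eq:U} and the weak type $(1,1)$ of $M$, the normalized set in \eqref{eq:H} has Lebesgue measure at most $C/L$. So \eqref{eq:log} implies \eqref{eq:H} when $\log L$ is a large multiple of $a$, and Lemma~\ref{lm:self} applies.

Next assume \eqref{eq:Cp} and put $\lambda_0=2\cT(Q)/|Q|$. The set $\{x\in Q:w(x)>\lambda/2\}$ has measure at most $\lambda_0|Q|/\lambda$. Therefore
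\begin{equation}\label{eq:FW}
\begin{split}
\int_QM(w\chi_Q)&\le\lambda_0|Q|+C\int_{\lambda_0}^\infty w(\{x\in Q:w(x)>\lambda/2\})\frac{d\lambda}\lambda\\
&\lesssim K\delta^{-1}\cT(Q).
\end{split}
\end{equation}
This gives the last assertion.
\end{proof}

We also use two pointwise estimates.

\begin{Proposition}[\cite{CoR,LN}]\label{prop:sparse}
\textup{(a)} If $T$ is an $m$-linear Calder\'on--Zygmund operator and the $f_i$ are bounded with compact support, then there are at most $3^n$ sparse families $\cS_j$ such that\[
|T(\vec f)|\le C_T\sum_j\sum_{Q\in\cS_j}\Big(\prod_{i=1}^m\frac1{|Q|}\int_Q|f_i|\Big)\chi_Q\quad\text{a.e.}
\]
\textup{(b)} If $f$ is as in Theorem~\ref{thm:m2}, then there is a sparse family $\cS$ such that
\[
|f|\le C\sum_{Q\in\cS}\Big(\inf_c\frac1{|Q|}\int_Q|f-c|\Big)\chi_Q\quad\text{a.e.}
\]
\end{Proposition}

\begin{proof}[Proofs of Theorem~\ref{thm:m1} and Theorem~\ref{thm:m2}]
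There are two parts.

(i) \emph{The upper bounds.} Let $w\in C_p$. Then $[w]_{C_p}<\infty$ by \eqref{eq:FW}. Let $E\subset Q$, $\zeta=|E|/|Q|\in(0,1)$ and $w_Q=w(Q)/|Q|>0$. Splitting $E$ according to whether $w\le\zeta^{-1/2}w_Q$, we get
\[
w(E)\le\zeta^{1/2}w(Q)+\frac2{\log(1/\zeta)}\int_Qw\log^+\frac w{w_Q}.
\]
By Stein's inequality \cite{St}, the integral is at most $C\int_QM(w\chi_Q)$. So \eqref{eq:log} holds with $s=1$ and $a\simeq1+[w]_{C_p}$. By Lemma~\ref{lm:log}, \eqref{eq:Cp} holds with $K\simeq1$ and $1/\delta\simeq1+[w]_{C_p}$.

The function
\begin{equation}\label{eq:mu}
\mu(Q)=\prod_{i=1}^m\Big(\int_Q|f_i|\Big)^{1/m}
\end{equation}
is superadditive by H\"older's inequality, and $(\theta^*)^m\le\mathcal M(\vec f)$. Since $\theta(Q)\le3^n\theta(3Q)$, Proposition~\ref{prop:sparse}(a) and Theorem~\ref{thm:m4} with $r=m$ give the upper bound in Theorem~\ref{thm:m1}.

The function $\mu(Q)=\inf_c\int_Q|f-c|$ is also superadditive, and for it $\theta^*\le M^\#f$. Proposition~\ref{prop:sparse}(b) and Theorem~\ref{thm:m4} with $r=1$ give the upper bound in Theorem~\ref{thm:m2}.

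(ii) \emph{The lower bounds.} We use the test function of \cite{Mu,Sa,Ya}. For $E\subset Q$ with $|E|>0$, let
\[
g=\log^+\Big(\frac{|Q|}{|E|}M\chi_E\Big).
\]
It is supported in $3Q$ and equals $\log(|Q|/|E|)$ a.e.\ on $E$. The weak type $(1,1)$ of $M$ gives $\int g\lesssim|Q|$, and $\|g\|_{\mathrm{BMO}}\lesssim1$ by the Coifman--Rochberg theorem \cite{CR}. Hence $M^\#g\lesssim M\chi_Q$. So \eqref{eq:FS} implies \eqref{eq:log} with $s=p$ and $a\simeq1+N$, and Lemma~\ref{lm:log} finishes the proof of Theorem~\ref{thm:m2}.

Let $R_j$ be the linear Riesz transforms. By the Fefferman--Stein decomposition \cite{FS}, $g=\varphi_0+\sum_{j=1}^nR_j\varphi_j$ modulo constants, with $\|\varphi_j\|_\infty\lesssim1$. Put $\psi_j=\varphi_j\chi_{3Q}$. By the smoothness of the kernels, $g-\sum_jR_j\psi_j$ differs on $Q$ from a constant by $O(1)$. Averaging over $Q$ and using the $L^2$ boundedness of $R_j$ shows that this constant is also $O(1)$.

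Integrating the kernel of $\mathcal R_j$ over all $y_2,\dots,y_m$ gives $c_{m,n}>0$ times the kernel of $R_j$, and it turns a truncation into an average of truncations. If $x\in Q$ and $y_1\in3Q$, the part of this integral where some $y_i\notin3Q$ is $O(|Q|^{-1})$. Therefore, with $\vec\psi_j=(\psi_j,\chi_{3Q},\dots,\chi_{3Q})$,
\[
\mathcal R_j(\vec\psi_j)=c_{m,n}R_j\psi_j+O(1)\qquad\text{a.e.\ on }Q.
\]
It follows that $\log(|Q|/|E|)\lesssim1+\sum_j|\mathcal R_j(\vec\psi_j)|$ a.e.\ on $E$. Since $\mathcal M(\vec\psi_j)\lesssim(M\chi_Q)^m$, we obtain \eqref{eq:log} with $s=q$ and $a\simeq1+\max_jN_{\mathcal R_j}(w)$. Lemma~\ref{lm:log} finishes the proof of Theorem~\ref{thm:m1}.
\end{proof}

The upper bound uses nothing about $T$ except its sparse bound. For instance, it also holds for the maximal truncations of linear Calder\'on--Zygmund operators with Dini kernels, by \cite{La}.

\section{Proof of Theorem~\ref{thm:m3}}

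Now $d=n-\alpha/m<n$. For a dyadic grid $\sD$ and a measure $\nu$, let
\[
W\nu=\sum_{Q\in\sD}\Big(\frac{\nu(Q)}{\ell(Q)^d}\Big)^m\chi_Q.
\]
We identify a function $f\ge0$ with the measure $f\,dx$. Since $dm=mn-\alpha$, summing a geometric series in the kernel gives
\begin{equation}\label{eq:WI}
Wf\lesssim\mathcal I_\alpha(f,\dots,f).
\end{equation}
The following lemma provides a substitute for the logarithmic test function.

\begin{Lemma}\label{lm:test}
Suppose that \eqref{eq:MW} holds. If $\nu$ is a measure on $B(z,4)$ of mass at most $1$, then for every integer $J\ge1$,
\[
w(\{W\nu>J2^{Jm}\})\lesssim(N/J)^q\,\cT(z,1).
\]
\end{Lemma}
\begin{proof}
Averaging $\nu$ over the cubes of a fine generation does not change the terms of $W\nu$ that come from larger cubes. By monotone convergence, we may therefore assume that $\nu$ is a bounded function supported in $B(z,5)$.

For $1\le j\le J$, let $\mathcal Q_j$ be the family of maximal $Q\in\sD$ with $\nu(Q)>2^j\ell(Q)^d$, and let $\Omega_j$ be its union. These cubes satisfy $\ell(Q)<1$ and $\nu(Q)\le2^{j+d}\ell(Q)^d$. In particular, a cube belongs to at most $n$ of the families. Define
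\[
\varphi_j=2^{-j}\Big(\nu\chi_{\bbR^n\setminus\Omega_j}+\sum_{Q\in\mathcal Q_j}\frac{\nu(Q)}{|Q|}\chi_Q\Big),\qquad f=\sum_{j=1}^J\varphi_j.
\]

Let $R\in\sD$. If $R$ lies in no cube of $\mathcal Q_j$, then $\varphi_j(R)=2^{-j}\nu(R)\le\ell(R)^d$. These $j$ contribute at most $2\ell(R)^d$ to $f(R)$. If $R\subset Q\in\mathcal Q_j$, then $\varphi_j(R)\le2^d\ell(Q)^{d-n}|R|$. Since $d<n$ and each $Q$ occurs at most $n$ times, these $j$ contribute $O(\ell(R)^d)$. So $f(R)\lesssim\ell(R)^d$ for all dyadic cubes, and hence for all cubes. As $f$ is supported in $B(z,5+\sqrt n)$,
\[
\mathcal M_\alpha(f,\dots,f)(x)\lesssim(1+|x-z|)^{-dm}.
\]

We have $f(Q)>\ell(Q)^d$ for $Q\in\mathcal Q_j$, so $Wf\ge J/n$ on $\Omega_J$. If $x\notin\Omega_J$, then $f(R)\ge2^{-J}\nu(R)$ for every dyadic $R\ni x$, so $Wf(x)\ge2^{-Jm}W\nu(x)$. Thus $Wf\ge J/n$ on $\{W\nu>J2^{Jm}\}$. The lemma now follows from \eqref{eq:WI} and \eqref{eq:MW}.
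\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:m3}]
Suppose that \eqref{eq:C} holds. By monotone convergence we may assume that the $f_i$ are bounded. Define $\mu$ by \eqref{eq:mu}, so that $(\theta^*)^m\le\mathcal M_\alpha(\vec f)$. Splitting the integral according to the size of $\max_i|x-y_i|$, as in \cite{Mo,LMS}, gives
\[
\mathcal I_\alpha(\vec f)\lesssim\sum_{Q\in\sD}\theta(3Q)^m\chi_Q
\]
at every point. So \eqref{eq:MW} follows from Theorem~\ref{thm:m4} with $r=m$ and $\cS=\sD$.

Conversely, suppose that \eqref{eq:MW} holds. By Lemma~\ref{lm:self}, it suffices to verify \eqref{eq:H}. The constant $N$ does not change if $w$ is dilated or multiplied by a constant, so we may use the normalization of \eqref{eq:U}. A ball $B(y,t)$ lies in $3Q$, where $Q\ni y$ is the standard dyadic cube of sidelength $t$. By \eqref{eq:U} and Proposition~\ref{prop:three},
\[
U(y,1)^m\lesssim1+\sum_{k=1}^{3^n}W_k\nu(y),\qquad y\in B(z,3),
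\]
where $W_k$ is the operator $W$ of the $k$-th grid of triples. Apply Lemma~\ref{lm:test} to a fixed multiple of $\nu$. For $L^m=CJ2^{Jm}$, it shows that the set in \eqref{eq:H} has $w$-measure at most $C(N/J)^q$. This is at most $\ep_0$ when $J$ is large, uniformly in $z$ and $R$.
\end{proof}

\section{Examples}

We close with two examples concerning the hypotheses.

The first shows that $\beta$ in Theorem~\ref{thm:m3} cannot be fixed in advance. Let $0<\gamma<q(mn-\alpha)$, and suppose that $w(B(x,t))\simeq t^\gamma$ for all $x\in\operatorname{supp}w$ and $t>0$. The tails are finite, and $\cT(Q)\simeq\ell(Q)^\gamma$ whenever $Q$ meets the support. Also $w(E)\lesssim\mathcal H^\gamma(E)$, so \eqref{eq:C} holds with $\beta=\gamma$. It fails for every $\beta>\gamma$, because then $\mathcal H^\beta(\operatorname{supp}w)=0$. Hence \eqref{eq:MW} holds for $w$ if and only if $\gamma>n-\alpha/m$. In particular, \eqref{eq:C} with $\beta=d$ is not sufficient, and \eqref{eq:C} with any one $\beta>d$ is not necessary.

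The second shows that the upper bound in Theorem~\ref{thm:m1} fails when $p=mq<1$. (We do not treat the endpoint $q=1/m$.) Let $J$ be a large power of $2^n$ and $\ep=J^{1-1/p}$. Divide $[0,1)^n$ into $J$ equal cubes. At the center of the $j$-th one place concentric cubes $E_j\subset Q_j$ with $|Q_j|=\ep/J$ and $|E_j|=\ep^2/J$. Let $w=w_0+w_1$, where
\[
w_0(x)=(1+|x|)^{np/2-n},\qquad w_1=\ep^{p-2}\sum_j\chi_{E_j}=\sum_j|E_j|^{p-1}\chi_{E_j}.
\]
Then $w_0\in A_1$ and the tails are finite. If $Q$ meets $[0,1)^n$, then $\cT_p(Q)\gtrsim\min\{|Q|^p,|Q|^{p/2}\}$.

Let $E\subset Q$. If $|Q|\le1/J$, then $w_1(E)\lesssim|E|^p$. If $|Q|>1/J$, then
\[
w_1(E)\lesssim\min\big\{\ep^p\min\{|Q|,1\},\ \ep^{p-2}|E|\big\}\le\min\{|Q|,1\}^{1-p/2}|E|^{p/2}.
\]
So \eqref{eq:Cp} holds uniformly in $J$, and $[w]_{C_p}\lesssim1$ by \eqref{eq:FW}.

Let $F=\bigcup_jQ_j$. Let $Q_j^-$ be the part of $Q_j$ where the first coordinate is smaller than that of the center by at least $\ell(E_j)$. Take $f_1=\sum_j\pm\chi_{Q_j^-}$ with independent random signs, and $f_i=\chi_F$ for $i\ge2$. Since $|F|=\ep$ and $w_1(\bbR^n)=\ep^p$, Kolmogorov's inequality and the decay of $M\chi_F$ give
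\[
\int\mathcal M(\vec f)^q\,w\le\int(M\chi_F)^p\,w\lesssim\ep^p.
\]
On $E_j$ we have $\mathcal R_1(\chi_{Q_j^-},\chi_F,\dots,\chi_F)\gtrsim\log(1/\ep)$, because the kernel is positive there. Averaging over the signs, we find a choice for which
\[
\int|\mathcal R_1(\vec f)|^q\,w\gtrsim\ep^p\log^q(1/\ep).
\]
Hence $N_{\mathcal R_1}(w)\gtrsim\log(1/\ep)$, which is unbounded as $J\to\infty$.

\end{document}
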